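\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\pb}{\overline\partial}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\wk}{\rightharpoonup}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\W}{\mathcal W}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathsf E}
\newcommand{\NV}{\mathrm{NV}}
\newcommand{\e}{\mathbf e}
\renewcommand{\Re}{\operatorname{Re}}
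\DeclareMathOperator{\dv}{div}

\title[Unconditional well-posedness for Novikov--Veselov]{Sharp unconditional well-posedness for the Novikov--Veselov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35A02, 35D30, 35Q53}
\keywords{Novikov--Veselov equation, unconditional uniqueness, gauge transform, convex integration}

\begin{document}

\begin{abstract}
Chapouto, Correia and Ramos constructed a local flow for the Novikov--Veselov equation in $H^s(\R^2)$, $s>-1$, at every energy, by taking limits of smooth solutions. We show that these limits are distributional solutions, and that they are the only ones in $C_tH^s$ if and only if $s>-\frac12$. Uniqueness holds among all locally square-integrable solutions, with no auxiliary space-time bound. For $-1<s\le-\frac12$, endpoint included, every datum has infinitely many solutions. The first result rests on a normal form valid for weak solutions and on a localized gauge transform. The second is proved by convex integration with wave packets at many frequencies which share a single forcing term.
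\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem and main results}

This paper is about uniqueness of real solutions to the Novikov--Veselov equation at energy $E\in\R$,
\begin{equation}\tag{NV}\label{NV}
\pa_tu+(\pa^3+\pb^3)u+\tfrac32\Re\pa(uBu)+2E\Re\pa Bu=0,\qquad x\in\R^2.
\end{equation}
Here $\pa=\frac12(\pa_1+i\pa_2)$, $\pb=\frac12(\pa_1-i\pa_2)$ and $B=\pb^{-1}\pa$, as in \cite{CCR}. The equation is an integrable two-dimensional extension of KdV \cite{VN}, and its scaling-critical Sobolev exponent is $-1$.

Local well-posedness in $H^s(\R^2)$ for $s>\frac12$ is due to Angelopoulos \cite{An} when $E=0$ and to Kazeykina and Mu\~noz \cite{KM} when $E\neq0$. Adams and Gr\"unrock \cite{AG} reached $s>-\frac34$ for $E=0$. On the integrable side, Nachman, Perry and Tataru \cite{NPT} extended the zero-energy flow continuously and globally to the range of the Miura map in $\dot H^{-1}+L^1$. For general data, the whole subcritical range was recently covered by Chapouto, Correia and Ramos.

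\begin{theorem}[{\cite[Theorem 1.1]{CCR}}]\label{thm:CCR}
Let $E\in\R$, $s>-1$ and $u_0\in H^s$. There are $T=T(\|u_0\|_{H^s},|E|)>0$ and $u\in C([0,T];H^s)$ such that the solutions with smooth data converging to $u_0$ in $H^s$ converge to $u$ in $C([0,T];H^s)$. The map $u_0\mapsto u$ is analytic.
\end{theorem}

This identifies $u$ only as a limit. For $s>-\frac34$, uniqueness is known within a Bourgain space $X^{s,b}$; see \cite{AG} and \cite[Theorem A.1]{CCR}. One would like to know whether the equation itself determines $u$, that is, whether well-posedness is \emph{unconditional} in the sense of Kato \cite{Ka}. We ask this for the following class, which requires only that the nonlinearity be a locally integrable product.

\begin{definition}\label{def:weak}
A \emph{weak solution in $H^s$} on $[0,T]$ is a weakly continuous map $u:[0,T]\to H^s(\R^2;\R)$ which belongs to $L^2_{\rm loc}((0,T)\times\R^2)$ and satisfies \eqref{NV} in the sense of distributions.
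\end{definition}

Since $B$ is pseudolocal, $Bu$ is then also in $L^2_{\rm loc}$; see \eqref{far}. Nothing is assumed about the local $L^2$ norms as $|x|\to\infty$ or $t\to0$. For $s\ge0$ the $L^2_{\rm loc}$ condition is automatic. Our main result answers the question for every $s$.

\begin{theorem}\label{thm:main}
Let $E\in\R$, $s>-1$ and $u_0\in H^s(\R^2)$, and let $u$ and $T$ be as in Theorem~\ref{thm:CCR}.
\begin{enumerate}
\item[(i)] The function $u$ is a weak solution, and
\begin{equation}\label{uloc}
\sup_{x_0\in\R^2}\int_0^T\!\!\int_{|x-x_0|<1}u^2\,dx\,dt<\infty.
\end{equation}
\item[(ii)] If $s>-\frac12$, then on any time interval there is at most one weak solution in $H^s$ with datum $u_0$. In particular, \eqref{NV} is unconditionally well-posed in $H^s$.
\item[(iii)] If $s\le-\frac12$, there are infinitely many weak solutions in $C([0,T];H^s)$ with datum $u_0$. More precisely, for every real $\psi\in C_c^\infty((0,T)\times\R^2)$ and every $\eps>0$ there is a weak solution $u+\Delta\psi+w$ with
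\[
w\in C([0,T];H^{-1/2})\cap L^2((0,T)\times\R^2),\qquad w(0)=0,\qquad\|w\|_{L^\infty_tH^{-1/2}}\le\eps.
\]
\end{enumerate}
\end{theorem}

Taking $u_0=0$ in (iii), we see that for every $s\in\R$, weak solutions in $C_tH^s$ are determined by their data if and only if $s>-\frac12$.

\begin{remark}
The threshold is neither the scaling exponent nor the exponent $0$ at which $uBu$ ceases to make sense at fixed time. For $-\frac34<s\le-\frac12$ the equation can be solved by a direct contraction in $X^{s,b}$, and yet it has other distributional solutions, which also obey \eqref{uloc}. Part (ii), and part (iii) for $u_0=0$, do not use \cite{CCR}. We do not address well-posedness at $s=-1$.
\end{remark}

\begin{remark}
We know of no earlier low-regularity result on unconditional uniqueness for \eqref{NV}. For KdV, uniqueness in $C_tL^2$ is due to Zhou \cite{Zh} on the line and to Babin, Ilyin and Titi \cite{BIT} on the circle. Distributional solutions with $H^{-1}(\R)$ data were constructed in \cite{BK,KV}, and uniqueness of the differently defined Green solutions is studied in \cite{Ou}. Non-uniqueness for periodic dispersive equations was obtained by Christ \cite{Ch} and, by convex integration, in \cite{GMPR,Pe}. In those works the nonlinearity is interpreted in a generalized sense.
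\end{remark}

\subsection{Overview of the method}

The following heuristic explains the exponent. Consider a wave packet of frequency $N$, width $N^{-1/2}$ and $H^{-1/2}$ norm $\alpha$. It travels a unit distance in time $N^{-2}$ without spreading. It can be created and later removed by a forcing $\dv F$ with $\|F\|_{L^1_{t,x}}\sim\alpha/N$. In the meantime its self-interaction produces a low-frequency flux of size $\alpha^2/N$. A solution can force itself only if the flux exceeds the cost, whereas an $H^s$ bound gives $\alpha\les N^{-1/2-s}$.

\emph{Uniqueness.} As in \cite{CCR}, we pass to a gauge variable in which the high$\times$high interactions disappear. The difficulty is that the chain rule is not available for weak solutions. The situation resembles the rigid side of Onsager's conjecture \cite{CET}, but a commutator estimate is not enough. The new ingredient is Lemma~\ref{lem:key}, which turns the heuristic above into an inequality. It yields a normal form for weak solutions, and hence smooth approximations with a small error. The gauge is nonlocal, while we have no control of $u^2$ at infinity. We therefore use a Miura map with a mass term, and take the mass so large far away that this region is screened off.

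\emph{Non-uniqueness.} We follow the convex integration scheme of De Lellis and Sz\'ekelyhidi \cite{DS}, with travelling building blocks and temporal correctors as in \cite{BCV} and with temporal intermittency as in \cite{CL}. At the endpoint a single frequency does not suffice, because $\alpha$ must be small. We use $J$ separated frequencies and nest their forcings, as in a Riesz product \cite{Zy}, so that the total $L^1$ cost is that of one frequency. The ratio of flux to cost becomes $J\alpha$, while the $H^{-1/2}$ norm is $J^{1/2}\alpha$. We take $\alpha=J^{-3/4}$.

\subsection{Organization and notation}

Section~\ref{sec:prelim} contains algebraic identities and linear estimates. Section~\ref{sec:nf} establishes the normal form, and Section~\ref{sec:gauge} derives and studies the gauged equation. Section~\ref{sec:ci} contains the building blocks for non-uniqueness. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

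Fix a smooth radial function $0\le\chi\le1$, equal to $1$ on $|x|\le1$ and supported in $|x|\le2$. For dyadic $N\ge1$ let $P_{\le N}=\chi(D/N)$. Let $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$ and $P_1=P_{\le1}$, and write $f_N=P_Nf$, $f_{\le N}=P_{\le N}f$. In mixed norms $L^pX$ the first exponent refers to time, and $\|\cdot\|_p$ is the $L^p$ norm in all variables of the function. The exponent $a+$ means $a+\eps$ for arbitrarily small $\eps>0$. We use freely that multiplication maps $H^a\times H^b$ to $H^{a+b-1}$ if $a,b<1$ and $a+b>0$, and that $H^a$ multiplies $H^b$ if $a>1$ and $|b|\le a$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Miura identity}

Set $q=-u/4$, $e=-E/3$, and
\[
L=\pa^3+\pb^3=\tfrac14\pa_1(\pa_1^2-3\pa_2^2),\quad\D=\pa_t+L,\quad\N(f,g)=-3\Re\pa(fBg+gBf).
\]
With $L_E=2E\Re\pa B$, equation \eqref{NV} reads $\NV(q)=0$, where
\[
\NV_0(q)=\D q+\N(q,q),\qquad\NV(q)=\NV_0(q)+L_Eq=\D q-6\Re\pa\big((q+e)Bq\big).
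\]
The kernel of $B$ is smooth away from $0$ and homogeneous of degree $-2$. Hence, if $f\in H^s$ vanishes within distance $R\ge1$ of $x$,
\begin{equation}\label{far}
|\nabla^kBf(x)|\les R^{-1-k}\|f\|_{H^s}.
\end{equation}

For real $\phi$ we always write
\[
v=\pa\phi,\quad m=\pa\pb\phi,\quad n=|v|^2,\quad M(\phi)=m+n,\quad C(\phi)=2\Re(v^3-3vBn).
\]
The next lemma is a form of Bogdanov's Miura transformation \cite{Bo}.

\begin{lemma}
For smooth real $\phi$, with $\gamma=\D\phi+C(\phi)$,
\begin{align}
\D n+\N(m,m)&=2\Re(\bar v\,\D v),\label{quad}\\
\NV_0(M(\phi))&=\pa\pb\gamma+2\Re(\bar v\,\pa\gamma).\label{miura}
\end{align}
\end{lemma}

\begin{proof}
We have $\pa\bar v=\pb v=m$ and $Bm=\pa v$. Thus $\pa^3n-3\pa(mBm)=\bar v\pa^3v+v\pa^3\bar v$. Adding the conjugate gives \eqref{quad}, which is the quadratic part of \eqref{miura}. For $c=v^3-3vBn$ one computes
\[
\pb c=-3(mBn+nBm),\qquad\bar v\pa c+v\pb c=-3\pa(nBn).
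\]
These identities give the cubic and quartic parts.
\end{proof}

\subsection{Linear estimates}

Let $\omega_0(\xi)=\frac14\Re\xi^3$, so that $e^{-tL}=e^{it\omega_0(D)}$. We also use the symbols
\begin{equation}\label{symbols}
\omega_0-E\frac{\Re\xi^3}{|\xi|^2}\quad(|E|\ll1),\qquad\omega_0\Big(1-\frac{E}{\lambda^2+|\xi|^2/4}\Big)\quad(\lambda^2\gg|E|).
\end{equation}
Let $\omega$ be any of these three odd symbols, and $U(t)=e^{it\omega(D)}$. On $|\xi|\sim N\ge1$, after rescaling, $\omega$ is a small smooth perturbation of $\omega_0$, whose Hessian is nondegenerate. By stationary phase, the kernel $k$ of $U(t)$ smoothly localized to $|\xi|\sim N$ obeys
\begin{equation}\label{kernel}
|k(t,x)|\les N^2(1+N|x|+N^3|t|)^{-1}.
\end{equation}
For a bounded interval $I$ let $\|f\|_{X^{a,b}_I}=\|U(-t)f\|_{H^b(I;H^a)}$, the right side being the restriction norm. Let $b>\frac12$, $p>2$ and $\frac1p+\frac1{\tilde p}=\frac12$. On $I\times\R^2$,
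\begin{gather}
\|f_N\|_{L^pL^{\tilde p}}\les N^{-1/p}\|f_N\|_{X^{0,b}_I},\qquad\|f_N\|_{L^{2+}L^\infty}\les N^{-\frac12+}\|f_N\|_{X^{0,b}_I},\label{str}\\
\|f_Ng\|_{2}\les K^{1/2}N^{-1}\|f_N\|_{X^{0,b}_I}\|g\|_{X^{0,b}_I},\label{bil}\\
\sup_{x_0}\|f\|_{L^2(I\times\{|x-x_0|<1\})}\les\|f\|_{X^{-1,b}_I}.\label{ls}
\end{gather}
In \eqref{bil} the spectrum of $g$ lies in a square of side $K$ contained in $\{|\xi|\ll N\}$. These estimates are standard, and by transference it suffices to check them for free waves \cite{Ta}. The Strichartz estimates \eqref{str} follow from \eqref{kernel} and Bernstein's inequality. The bilinear estimate \eqref{bil} follows from Cauchy--Schwarz, since the two group velocities differ by $\sim N^2$. Estimate \eqref{ls} is the local smoothing effect \cite{CS}. We also recall from \cite{Ta} that for $-\frac12<b'\le0$, $\frac12<b<1+b'$ and $I=[t_0,t_1]$ with $|I|\le1$,
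\begin{equation}\label{duh}
\|f\|_{X^{a,b}_I}\les\|f(t_0)\|_{H^a}+|I|^{1+b'-b}\|(\pa_t-i\omega(D))f\|_{X^{a,b'}_I}.
\end{equation}

\section{A normal form for weak solutions}\label{sec:nf}

In Sections~\ref{sec:nf} and~\ref{sec:gauge} we fix
\[
-\tfrac12<s<0,\qquad\tfrac32<r<2+s.
\]
Let $\W$ be the space of real $w\in L^\infty(\R;H^s)\cap L^2(\R^3)$ such that
\[
\D w=F_0+\dv F_1+g,\qquad F_0,F_1\in L^1(\R^3),\quad g\in L^2H^{-2},
\]
with the natural norm. Set
\[
\Y=L^1H^{-r}+L^2H^{-2},\qquad\Z=L^1H^{3-r}\cap L^\infty L^2.
\]
Note that $H^{s-1}\subset H^{-r}$ and $3-r>1$. Therefore
\begin{equation}\label{NZ}
\|\N(f,g)\|_{L^1H^{-r}}\les\|f\|_{L^\infty H^s}\|g\|_{L^1H^{3-r}}.
\end{equation}
In this section $U(t)=e^{-tL}$. We let $\Pi$ be a real even smooth multiplier, equal to $1$ on $N/8\le|\xi|\le2N$ and supported in $|\xi|\sim N$.

\subsection{The work done by a rough force}

\begin{lemma}\label{lem:key}
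Let $1\le K\le N$. Let $f,F,H$ be real functions on $\R^3$, with spatial spectrum in $N/8\le|\xi|\le2N$, such that $\D f=F+H$ and
\[
\|f\|_{L^\infty L^2}\le\mu,\qquad N^2\|f\|_2^2+N^{-2}\|H\|_2^2\le\Lambda.
\]
If $\theta$ is real, $|\theta|\le1$, $|\nabla_x\theta|\le K$ and $|\pa_t\theta|\le KN^2$, then
\[
\Big|\int\theta f\,\D f\,dx\,dt\Big|\les\Lambda+\mu(KN)^{1/2}\|F\|_1.
\]
\end{lemma}

\begin{proof}
The contribution of $H$ is at most $\Lambda$. Let $k$ be the kernel of $\Pi^2U(t)$, and write $X,Y$ for points of $\R^3$. Then $k$ is real and even on $\R^3$, and by \eqref{kernel}
\begin{equation}\label{comm}
|\theta(X)-\theta(Y)|\,|k(X-Y)|\les KN.
\end{equation}
For real $g\in L^1(\R^3)$ put $\mathcal Eg=\int\Pi U(-t)g(t)\,dt$, so that
\[
\langle\mathcal Eg,\mathcal Eg'\rangle_{L^2}=\iint k(X-Y)g(X)g'(Y)\,dX\,dY.
\]
We argue as in the IMS localization formula \cite{CFKS}. With $\theta'=(4-\theta^2)^{1/2}$,
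\[
|4-\theta(X)\theta(Y)-\theta'(X)\theta'(Y)|\les|\theta(X)-\theta(Y)|.
\]
Hence \eqref{comm} gives
\begin{equation}\label{ims}
\|\mathcal E(\theta g)\|_2^2\le\|\mathcal E(\theta g)\|_2^2+\|\mathcal E(\theta'g)\|_2^2\le4\|\mathcal Eg\|_2^2+CKN\|g\|_1^2.
\end{equation}

Let $I=[t_0,t_1]$ and $F_I=\mathbf 1_IF$, and set
\[
e_I=\|f(t_0)\|_2+\|f(t_1)\|_2+\|H\|_{L^1_IL^2}+(KN)^{1/2}\|F_I\|_1.
\]
By Duhamel's formula on $[t',t_1]$ and \eqref{ims}, for $t'\in I$,
\begin{equation}\label{EI}
\|\mathcal E(F_{[t',t_1]})\|_2+\|\mathcal E(\theta F_{[t',t_1]})\|_2\les\|f(t')\|_2+e_I.
\end{equation}
Inserting Duhamel's formula for $f$, with $X=(t,x)$ and $Y=(t',y)$, we find
\begin{align*}
\int\theta fF_I={}&\langle U(-t_0)f(t_0),\mathcal E(\theta F_I)\rangle+\int_I\langle U(-t')H(t'),\mathcal E(\theta F_{[t',t_1]})\rangle\,dt'\\
&+\iint_{t'<t}\theta(X)k(X-Y)F_I(X)F_I(Y)\,dX\,dY.
\end{align*}
Exchanging $X$ and $Y$ and using \eqref{comm}, the last term equals $\frac12\langle\mathcal E(\theta F_I),\mathcal EF_I\rangle+O(KN\|F_I\|_1^2)$. By \eqref{EI},
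\begin{equation}\label{oneI}
\Big|\int\theta fF_I\Big|\les e_I^2+\int_I\|H(t)\|_2\|f(t)\|_2\,dt.
\end{equation}

It remains to choose a partition of $\R$. As $f$ is continuous in $L^2$, we can pick a point $t_j$ in each interval $[jN^{-2},(j+1)N^{-2}]$ so that $\sum_j\|f(t_j)\|_2^2\le\Lambda$. Let $\nu=\mu(KN)^{-1/2}$. After adding at most $\|F\|_1/\nu$ further points, every interval $I$ of the partition has $|I|\le2N^{-2}$ and $\|F_I\|_1\le\nu$. Then
\[
\sum_Ie_I^2\les\Lambda+\mu^2\nu^{-1}\|F\|_1+KN\nu\|F\|_1\les\Lambda+\mu(KN)^{1/2}\|F\|_1.
\]
Summing \eqref{oneI} completes the proof.
\end{proof}

\subsection{The normal form}

\begin{lemma}\label{lem:24}
We have $\|w_N\|_{L^2L^4}\les N^{\frac14+}\|w\|_\W$.
\end{lemma}

\begin{proof}
Let $\|w\|_\W\le1$. For $N=1$ use Bernstein's inequality. For $N\ge2$ write
\[
w_N=\mathcal G(\D w_N+N^2w_N),\qquad\mathcal Gf(t)=\int_0^\infty e^{-N^2t'}\Pi U(t')f(t-t')\,dt'.
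\]
By \eqref{kernel}, $\mathcal G:L^1L^1\to L^1L^\infty$ has norm $O(N^{-1}\log N)$. The kernel of $\mathcal G\mathcal G^*$ is $\frac12N^{-2}e^{-N^2|t|}k(t,x)$, so $\mathcal G:L^2L^2\to L^2L^\infty$ has norm $O(N^{-\frac32+})$. The argument of $\mathcal G$ is the sum of a term of size $N$ in $L^1(\R^3)$ and a term of size $N^2$ in $L^2(\R^3)$. Therefore
\[
\|w_N\|_{L^2L^4}^2\le\int\|w_N(t)\|_2\|w_N(t)\|_\infty\,dt\les N^{0+}\|w_N\|_{L^\infty L^2}+N^{\frac12+}\|w_N\|_2\les N^{\frac12+}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:nf}
There are continuous quadratic maps $\rho:\W\to\Z$ and $\HH:\W\to L^1H^{-r}$ such that
\[
\N(w,w)=\pa_t\rho(w)+\HH(w),\qquad\|\rho(w)\|_{L^\infty L^2}\les\|w\|_{L^\infty H^s}^2.
\]
If $w$ has bounded spatial spectrum, so does $\rho(w)$.
\end{proposition}

\begin{proof}
By polarization it suffices to prove boundedness, so let $\|w\|_\W\le1$. Put $w_N'=w_{\le N}+w_{\le N/2}-2w_{\le N/8}$, whose spectrum lies in $N/8\le|\xi|\le2N$. Telescoping and comparing supports gives
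\[
P_K\N(w,w)=P_K\N(w_{\le16K},w_{\le16K})+\sum_{N\ge32K}P_K\N(w_N,w'_N).
\]
By Lemma~\ref{lem:24} the first term is $O(K^{\frac32-r+})$ in $L^1H^{-r}$. This is summable, and we include it in $\HH$.

Let $V=\pb^{-1}w_N$ and $V'=\pb^{-1}w_N'$. The polarization of \eqref{quad} reads
\[
\N(w_N,w_N')=-\D n_N+\Sigma_N,\qquad n_N=\Re(\overline VV'),\quad\Sigma_N=\Re(\overline V\D V'+\overline{V'}\D V).
\]
Let $\mathsf A$ be convolution in time with $\delta^{-1}\mathbf 1_{[0,\delta]}$, where $\delta=(KN^2)^{-1}$. Then $1-\mathsf A=\pa_t\mathsf A'$, where the kernel of $\mathsf A'$ has $L^1$ norm $\delta/2$. Thus $P_K\N(w_N,w_N')=\pa_t\rho_{K,N}+\HH_{K,N}$ with
\[
\rho_{K,N}=P_K\big(\mathsf A'\N(w_N,w_N')-\mathsf An_N\big),\qquad\HH_{K,N}=P_K\mathsf A(\Sigma_N-Ln_N).
\]
Lemma~\ref{lem:24} and Bernstein's inequality give
\[
\|\rho_{K,N}\|_{L^1H^{3-r}}+\|P_KLn_N\|_{L^1H^{-r}}\les K^{3-r}N^{-\frac32+},\qquad
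\|\rho_{K,N}\|_{L^\infty L^2}\les KN^{-2-2s}\|w\|_{L^\infty H^s}^2.
\]
Both bounds are summable over $K\le N$.

Finally, $\Sigma_N$ is a linear combination of terms $f\D f$, where $f$ is the real or imaginary part of $V$, $V'$ or $V+V'$. Each $f$ satisfies the hypotheses of Lemma~\ref{lem:key} with $\mu\les N^{-1-s}$, $\|F\|_1\les1$ and $\Lambda=\Lambda_N$, where $\sum_N\Lambda_N\les1$. If $|\theta_0|\le1$, then a fixed multiple of $\mathsf A^*P_K\theta_0$ is an admissible $\theta$. By duality and Bernstein's inequality,
\[
\|P_K\mathsf A\Sigma_N\|_{L^1H^{-r}}\les K^{1-r}\big(\Lambda_N+K^{\frac12}N^{-\frac12-s}\big).
\]
This is summable because $r>\frac32$ and $s>-\frac12$.
\end{proof}

\subsection{Localization and smooth approximation}

\begin{proposition}\label{prop:approx}
Let $q$ be a weak solution in $H^{s_1}$, $s_1>s$. There is $A$, depending only on $\|q\|_{L^\infty H^s}$, with the following property. For every compact interval $J\subset(0,T)$ and every $R\ge1$ there is a function $q_R$ on $J\times\R^2$ such that:
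\begin{enumerate}
\item[(a)] $q_R=q$ for $|x|\le4R$, $\|q_R\|_{L^\infty H^s}\le A/2$, and $\NV(q_R)\in\Y$;
\item[(b)] there are $q_{R,j}\in W^{1,1}(J;H^\infty)$, bounded in $L^2(J\times\R^2)$ as $j\to\infty$, with $q_{R,j}\to q_R$ in $L^\infty H^s$ and $\NV(q_{R,j})\to\NV(q_R)$ in $\Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\chi_i(x)=\chi(x/(4^iR))$. Let $\zeta\in C_c^\infty(0,T)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ near $J$. Put $w=\zeta\chi_2q$ and $w'=\zeta\chi_3q$. Since $(q+e)Bq\in L^1_{\rm loc}$ and $[\D,\zeta\chi_i]q\in L^2H^{-2}$, both functions belong to $\W$.

From now on we work on $J$. By \eqref{far}, $\chi_2\N(q,q)-\chi_2\N(w',w')\in L^\infty H^{s-1}\subset\Y$. Hence, modulo $\Y$,
\[
\NV(w)=\NV(w)-\chi_2\NV(q)\equiv\N(w,w)-\chi_2\N(w',w')\equiv\pa_t\big(\rho(w)-\chi_2\rho(w')\big).
\]
On any open set where a function $f\in L^\infty H^s$ agrees with $q$,
\begin{equation}\label{inner}
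\NV(f)=6\Re\pa\big((q+e)B(q-f)\big).
\end{equation}
In particular $\chi_1\NV(w)\in\Y$. Therefore
\[
\varrho=(1-\chi_1)\big(\chi_2\rho(w')-\rho(w)\big)\in\Z
\]
satisfies $\NV(w)+\pa_t\varrho\in\Y$. Equivalently, $g:=\D w+\pa_t(\varrho+\rho(w))\in\Y$. Set $q_R=w+\varrho$. Then
\[
\NV(q_R)=g+\HH(w)+L\varrho+\N(2w+\varrho,\varrho)+L_Eq_R,
\]
and (a) follows from \eqref{NZ} and Proposition~\ref{prop:nf}.

For dyadic $j$ let $\varrho_j=P_{\le j}(\varrho+\rho(w))-\rho(w_{\le j})$ and $q_{R,j}=w_{\le j}+\varrho_j$. Since $s_1>s$, we have $w_{\le j}\to w$ in $\W$. So $\varrho_j$ is bounded in $\Z$ and tends to $\varrho$ in $L^1H^{3-r}\cap L^\infty H^s$. Moreover,
\[
\NV(q_{R,j})=P_{\le j}g+\HH(w_{\le j})+L\varrho_j+\N(2w_{\le j}+\varrho_j,\varrho_j)+L_Eq_{R,j},
\]
and each term converges in $\Y$. As $q_{R,j}$ has bounded spectrum, this identity also shows that $q_{R,j}\in W^{1,1}(J;H^\infty)$.
\end{proof}

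\section{The gauged equation}\label{sec:gauge}

\subsection{A gauge with variable mass}

Let $\eta\equiv1$, or $\eta=\eta_0+(1-\eta_0)\chi(x/R)$ with $0<\eta_0<1$ and $R\ge1$. For a large constant $\lambda$ set
\[
\kappa=\lambda^2\eta^{-2},\qquad G=(\kappa-\pa\pb)^{-1},\qquad G_j=\eta^jG\eta^{-j}.
\]
All constants in this subsection are independent of $\eta_0$ and $R$.

\begin{lemma}\label{lem:G}
For $\lambda$ large, $|j|\le5$, and $a,b\ge0$ with $a+b\le2$,
\[
\|G_j\|_{H^{-a}\to H^b}\les\lambda^{a+b-2},\qquad\|G_j\eta^{-1}\|_{H^{-1/2}\to H^{1/2}}\les\lambda^{-1}.
\]
\end{lemma}

\begin{proof}
We use the separation argument of \cite{EG}. For real $y\in H^2$,
\[
\|(\kappa-\pa\pb)y\|_2^2=\|\kappa y\|_2^2+\tfrac1{16}\|\Delta y\|_2^2+\tfrac12\|\kappa^{1/2}\nabla y\|_2^2-\tfrac14\int y^2\Delta\kappa,
\]
and $|\Delta\kappa|\les\lambda^{-2}\kappa^2$. Conjugation by $\eta^j$ changes $\kappa-\pa\pb$ by $O(\lambda^{-1}\kappa^{1/2})\nabla+O(\lambda^{-2}\kappa)$. Hence, for $|j|\le6$ and $\lambda$ large,
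\[
\|G_jf\|_{H^2}+\|\kappa^{1/2}\nabla G_jf\|_2+\|\kappa G_jf\|_2\les\|f\|_2.
\]
Since $G_j^*=G_{-j}$, the first bound follows by duality and interpolation. Also $\eta^{-1}G_j:L^2\to H^1$ has norm $O(\lambda^{-1})$. The operator $G_j\eta^{-1}$ equals $\eta^{-1}G_{j+1}$ and has adjoint $\eta^{-1}G_{-j}$. Interpolation gives the second bound.
\end{proof}

Fix $A$. For $\|q\|_{H^s}\le A$ we define the gauge variable $\phi=\Phi_\eta(q)$ by
\begin{equation}\label{gauge}
q=M(\phi)-\kappa\phi,\qquad\text{that is,}\qquad\phi=G(|\pa\phi|^2-q).
\end{equation}
This is the gauge of \cite{CCR}, with a mass in place of the frequency cutoff used there. We have $\|G|\pa\phi|^2\|_{H^{s+2}}\les\lambda^s\|\phi\|_{H^{s+2}}^2$, because $H^{s+1}\subset L^4$. So for $\lambda$ large in terms of $A$, equation \eqref{gauge} has a unique solution in a closed ball $\mathfrak B\subset H^{s+2}$ of radius $O(A)$, and the solution depends analytically on $q$. From now on $\lambda$ is fixed and large, and constants may depend on it.

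By elliptic regularity, $q\in W^{1,1}(J;H^\infty)$ implies $\phi\in W^{1,1}(J;H^\infty)$. For such $q$, we substitute \eqref{gauge} into $\NV(q)$ and use \eqref{miura} together with $\D(\kappa\phi)=\kappa\D\phi+[L,\kappa]\phi$. This gives
\begin{equation}\label{Aeq}
\mathcal A\big(\D\phi+C(\phi)\big)=S-\NV(q),
\end{equation}
where
\begin{align*}
\mathcal A\gamma&=(\kappa-\pa\pb)\gamma-2\Re(\bar v\pa\gamma),\\
S&=\kappa C(\phi)-[L,\kappa]\phi+6\Re\pa\big[(\kappa\phi-e)Bq+M(\phi)B(\kappa\phi)\big].
\end{align*}

We claim that whenever $\|q\|_{H^s}\le A$,
\begin{equation}\label{Sbd}
\|\eta^3B(\kappa\phi)\|_{H^{s+2}}+\|\eta^5S\|_{H^{s-1}}\les1.
\end{equation}
Indeed, $\kappa\phi=M(\phi)-q$ is bounded in $H^s$, and $\eta^2\kappa\phi=\lambda^2\phi$ is bounded in $H^{s+2}$. In the identity
\[
\eta^3B=B\eta^3+3[\eta,B]\eta^2+3[\eta,[\eta,B]]\eta+[\eta,[\eta,[\eta,B]]],
\]
the last two operators have order $-2$. Here one uses the symbol calculus for $B(1-P_1)$ and the fact that $BP_1$ is smoothing. This proves the first bound. The second follows from the first, from $C(\phi)\in L^{4/3}\subset H^{-1/2}$, and from the fact that $\eta^5\nabla^j\kappa$, $j\le3$, is a polynomial in $\eta$ and its derivatives.

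For $y=\eta^5\gamma$, the equation $\mathcal A\gamma=f$ becomes
\[
(1-\K)y=G_5\eta^5f,\qquad\K y=2G_5\Re(\bar v\pa y)-10G_5\eta^{-1}\big[\Re(\bar v\pa\eta)\,y\big].
\]
Our choice of $\lambda$ can be made so that, for all $\phi\in\mathfrak B$,
\begin{equation}\label{Kbd}
\|\K y\|_{H^{2-r}}\le\tfrac12\|y\|_{H^{2-r}},\qquad\|\K y\|_{H^{2-r}}\les\|v\|_{H^1}\|y\|_2.
\end{equation}
For the first term of $\K$ we use Lemma~\ref{lem:G} and the products $H^{s+1}\times H^{1-r}\to H^{s+1-r}$ and $H^1\times H^{-1}\to H^{-r}$. The former is allowed because $r<2+s$, and it leads to a factor $\lambda^{-1-s}$. For the second term we use Lemma~\ref{lem:G} and $L^4\times L^2\to H^{-1/2}$.

We can therefore define $\Gamma_\eta=\mathcal A^{-1}S$, with $\eta^5\Gamma_\eta$ bounded in $H^{2-r}$. For fixed $\eta$ it depends continuously on $q\in H^s$. When $\eta\equiv1$ we drop the subscript and regard $\Gamma$ as a function of $\phi\in\mathfrak B$. The identity $\Gamma=GS+2G\Re(\bar v\pa\Gamma)$ then shows that
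\begin{equation}\label{Glip}
\Gamma:\mathfrak B\to H^{s+1}\quad\text{is bounded and Lipschitz.}
\end{equation}

\subsection{Weak solutions satisfy the gauged equation}

\begin{proposition}\label{prop:gauged}
Let $q$ and $A$ be as in Proposition~\ref{prop:approx}, with $\|q\|_{L^\infty H^s}\le A$. Then $\phi=\Phi(q)$ is weakly continuous in $H^{s+2}$ on $[0,T]$, and in the sense of distributions
\begin{equation}\label{GNV}
\D\phi+C(\phi)=\Gamma(\phi).
\end{equation}
\end{proposition}

\begin{proof}
By Rellich's theorem, \eqref{gauge} passes to weak limits. Uniqueness in $\mathfrak B$ then gives the weak continuity.

\emph{Step 1: smooth functions.} Let $\tilde q\in W^{1,1}(J;H^\infty)$ with $\|\tilde q\|_{L^\infty H^s}\le A$, and let $\tilde\phi=\Phi_\eta(\tilde q)$. Suppose that $\eta^5\NV(\tilde q)=f_1+f_2$. By \eqref{Aeq}, the function $y=\eta^5(\D\tilde\phi+C(\tilde\phi)-\Gamma_\eta)$ satisfies, for almost every $t$,
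\[
(1-\K)(y+G_5f_2)=-G_5f_1-\K G_5f_2.
\]
Here $y+G_5f_2=\K y-G_5f_1\in H^{2-r}$. Moreover $\|\pa\tilde\phi(t)\|_{H^1}\les1+\|\tilde q(t)\|_2$ by \eqref{gauge}. So \eqref{Kbd} and Lemma~\ref{lem:G} give
\begin{equation}\label{ybd}
\|y\|_{L^1L^2}\les\|f_1\|_{L^1H^{-r}}+(1+\|\tilde q\|_{2})\|f_2\|_{L^2H^{-2}}.
\end{equation}

\emph{Step 2: screening.} Fix $J$ and take $q_R$, $q_{R,j}$ from Proposition~\ref{prop:approx}. Write $\eta^5=\eta_0^5+\tilde\chi$, where $\tilde\chi$ is supported in $|x|\le2R$ and has uniformly bounded derivatives. By \eqref{inner} and \eqref{far},
\[
\|\tilde\chi\,\NV(q_R)\|_{L^\infty H^{s-1}}\les R^{-1}.
\]
We apply \eqref{ybd} to $q_{R,j}$ and put this term into $f_1$. The rest of $\eta^5\NV(q_{R,j})$ has $\Y$-norm at most $\eta_0^5\|\NV(q_R)\|_\Y+o(1)$ as $j\to\infty$. Let $\phi_R=\Phi_\eta(q_R)$, and let $\Gamma_R$ be the corresponding $\Gamma_\eta$. For every test function $\theta$ supported in the interior of $J\times\{|x|\le R\}$, we obtain in the limit
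\[
|\langle\D\phi_R+C(\phi_R)-\Gamma_R,\theta\rangle|\les(R^{-1}+C_R\eta_0^5)\|\theta\|_{L^\infty L^2}.
\]
The constant $C_R$ may be very large, but it does not depend on $\eta_0$. We choose $\eta_0$ so that $C_R\eta_0^5\le R^{-1}$.

\emph{Step 3: the limit $R\to\infty$.} Fix $t$ outside a null set, and let $R$ run through the integers. On $|x|<R$ we have $\eta=1$ and $q_R=q$. So every weak limit point of $\phi_R(t)\in\mathfrak B$ solves \eqref{gauge} with $\eta\equiv1$, and equals $\phi(t)$. Consequently $q_R\wk q$ and $\kappa\phi_R\wk\lambda^2\phi$ in $H^s$, and $|\pa\phi_R|^2\wk|\pa\phi|^2$ in $L^2$.

In each product occurring in $C$, $S$ and $\mathcal A\Gamma_R$, one factor converges weakly along a subsequence. The other converges strongly on compact sets, in a space on which the product is continuous. This follows from Rellich's theorem, together with \eqref{Sbd} for the factor $B(\kappa\phi_R)$. Thus every weak limit point of $\eta^5\Gamma_R(t)$ in $H^{2-r}$ solves the equation defining $\Gamma(\phi(t))$, and coincides with it. Dominated convergence in $t$ yields \eqref{GNV}.
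\end{proof}

\subsection{Uniqueness for the gauged equation}

Now $\kappa=\lambda^2$ is constant. Separating the terms of $S$ with the most derivatives, we write \eqref{GNV} as
\begin{equation}\label{GNV2}
\pa_t\phi+(1-EG)L\phi=-C(\phi)+\mathcal Q(\phi)+\mathcal R(\phi),
\end{equation}
where
\begin{align*}
\mathcal Q(\phi)&=6\kappa G\Re\pa\big[\phi\,\pa^2\phi+B\phi\,\pa\pb\phi\big],\\
\mathcal R(\phi)&=G\big\{\kappa C(\phi)+6\Re\pa\big[(\kappa\phi-e)B(n-\kappa\phi)+\kappa nB\phi\big]+2\Re(\bar v\pa\Gamma)\big\}.
\end{align*}
We use the spaces $X^{a,b}_I$ for the second symbol in \eqref{symbols}. They are invariant under $B$, translations and complex conjugation.

The H\"older space $C^{1/2}$ multiplies $H^s$, and $H^{s+1}\cap L^\infty$ is an algebra. With \eqref{Glip} this gives, for $\phi,\phi'\in\mathfrak B$ and $v'=\pa\phi'$,
\begin{equation}\label{Rlip}
\|\mathcal R(\phi)-\mathcal R(\phi')\|_{H^{s+2}}\les(1+\|v\|_{C^{1/2}}+\|v'\|_{C^{1/2}})\|\phi-\phi'\|_{H^{s+2}}+\|v-v'\|_{C^{1/2}}.
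\end{equation}

\begin{lemma}\label{lem:multi}
For $0<\sigma<1$ there is $b'\in(-\frac12,0)$ such that, for all $b>\frac12$ and $|I|\le1$,
\[
\|v_1B(v_2v_3)\|_{X_I^{1+\sigma,b'}}\les\prod_{j=1}^3\|v_j\|_{X_I^{\sigma,b}},\qquad
\|f\nabla^2g\|_{L^2_IH^\sigma}\les\|f\|_{X_I^{1+\sigma,b}}\|g\|_{X_I^{1+\sigma,b}}.
\]
The first bound also holds without $B$.
\end{lemma}

\begin{proof}
Let the $v_j$ have dyadic frequencies $N_j$, ordered as $N_{\max}\ge N_{\rm med}\ge N_{\min}$, and unit norm in $X_I^{0,b}$. We show that for $p>1$ close to $1$,
\begin{equation}\label{tri}
\|v_1B(v_2v_3)\|_{L^pL^2}\les N_{\max}^{-1}N_{\rm med}^{\sigma/2}.
\end{equation}
Since $L^pL^2\subset X^{0,b'}$ for $b'=\frac12-\frac1p$, the first bound then follows by dyadic summation.

If $N_{\rm med}\sim N_{\max}$, we use \eqref{str} with time exponent $2p$ for the two highest frequencies, and Bernstein's inequality for the lowest. Otherwise write $B=\sum_{K\in2^{\mathbb Z}}B_K$, where the $B_K$ have kernels bounded in $L^1$. Only $O(1+\log N_{\rm med})$ values $K\ge1$ contribute. For each of them we are reduced to a product of translates. We apply \eqref{bil} to the highest and lowest frequencies and the $L^{2+}L^\infty$ bound to the remaining one. This gives $N_{\max}^{-1}N_{\min}^{1/2}N_{\rm med}^{-1/2+}$.

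Values $K<1$ occur only if $N_1=N_{\max}$. In that case we cut the spectra of $v_2$ and $v_3$ into squares of side $K$, each of which interacts with $O(1)$ others. We apply \eqref{bil} to $v_1$ and the piece of $v_2$, Bernstein's inequality to the piece of $v_3$, and Cauchy--Schwarz over the squares. The result is $K^{3/2}N_1^{-1}$, which is summable. This proves \eqref{tri}, and the argument without $B$ is simpler.

For the second bound, use \eqref{bil} when $f$ has much lower frequency than $g$. Otherwise use \eqref{str} with $p=4$ for both factors.
\end{proof}

\begin{proposition}\label{prop:uniq}
Two weakly continuous solutions $[0,T]\to\mathfrak B$ of \eqref{GNV} with the same initial value coincide.
\end{proposition}

\begin{proof}
We may assume $T\le1$. Let $\phi$ be such a solution. By \eqref{Glip}, the right side of \eqref{GNV2} is $-C(\phi)$ plus an element of $L^\infty H^{s+1}$.

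\emph{Step 1: a Strichartz bound.} Since $v\in L^\infty H^{1/2}$, we have $\|v(\cdot+y)-v\|_{L^\infty L^3}\les|y|^{1/6}$. Hence $\|P_NC(\phi)\|_{L^\infty L^1}\les N^{-1/6}$. In Duhamel's formula we apply \eqref{kernel} to this term and \eqref{str} to the others, and find
\[
\|v_N\|_{L^2L^\infty}\les N^{-\frac16+}+N^{-s-\frac12+}.
\]
Thus $v\in L^2C^\eps$ for some $\eps>0$. As $\|Bn\|_\infty\les\|v\|_{C^\eps}^2+\|n\|_2$, the fractional Leibniz rule gives $C(\phi)\in L^1H^{s+1}$.

\emph{Step 2: entering a Bourgain space.} The function $g=U(-t)\phi_N$ satisfies
\[
\|g\|_{L^\infty L^2}\les N^{-s-2},\qquad\|\pa_tg\|_{L^1L^2}\les N^{-s-1},\qquad\|\pa_tg\|_{L^2L^2}\les N^{1/2}.
\]
Extend $g$ to $\R$ by reflection and a cutoff. Then $\|g(\cdot+\tau)-g\|_2^2\les\min(|\tau|N^{-2s-3},\tau^2N)$. Fix $0<\sigma<s+\frac12$. It follows that $\phi\in X^{1+\sigma,b}_{[0,T]}$ for all $b>\frac12$ close to $\frac12$. By \eqref{str}, $v\in L^2C^{1/2}$, and \eqref{Rlip} with $\phi'=0$ gives $\mathcal R(\phi)\in L^2H^{s+2}$.

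\emph{Step 3: recovering the regularity.} Choose $b'$ so that Lemma~\ref{lem:multi} holds for both $\sigma$ and $s+1$, and take $b<1+b'$. Write $\delta_yf=f(\cdot+y)-f$. On a short interval $I=[t_0,t_1]$, whose length does not depend on $y$ or $t_0$, \eqref{duh} and Lemma~\ref{lem:multi} give
\[
\|\delta_y\phi\|_{X^{1+\sigma,b}_I}\les\|\delta_y\phi(t_0)\|_{H^{1+\sigma}}+\|\delta_y\mathcal R(\phi)\|_{L^2H^{1+\sigma}}.
\]
Square and integrate against $|y|^{-2-2(s+1-\sigma)}dy$. Since $0<s+1-\sigma<1$, we obtain $\phi\in X^{s+2,b}_I$. Finitely many overlapping intervals cover $[0,T]$.

\emph{Step 4: the difference.} Let $\phi,\phi'$ be two solutions with $\phi(t_0)=\phi'(t_0)$. By \eqref{duh}, \eqref{Rlip}, \eqref{str} and Lemma~\ref{lem:multi} with exponent $s+1$,
\[
\|\phi-\phi'\|_{X^{s+2,b}_I}\les|I|^{1+b'-b}\|\phi-\phi'\|_{X^{s+2,b}_I},
\]
with a constant independent of $I$. So $\phi=\phi'$ on a short interval, and by iteration on $[0,T]$.
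\end{proof}

\section{Wave packets which share a forcing}\label{sec:ci}

Fix $T>0$ and $R\ge1$, and let $\Omega=(0,T)\times(-R,R)^2$. All space-time norms are taken on $(0,T)\times\R^2$. We measure errors by
\[
\|f\|_*=\inf\big\{\|\rho\|_{L^\infty L^2}+\|\rho\|_{L^1W^{2,1}}+\|F\|_1:\ f=\pa_t\rho+\dv F\big\},
\]
where $\rho\in C([0,T];L^2)$ is supported in $|x|\le4R$ and $\rho(0)=0$.

In this section, for functions supported in $\overline\Omega$, we write $f_N\wk f$ if $f_N$ is bounded in $L^1$ and $\int_0^t\!\int(f_N-f)\theta(x)\,dx\,dt'\to0$ uniformly in $t$ for every smooth $\theta$. Here $N$ is just an index. Then
\begin{equation}\label{weakstar}
f_N\wk f\quad\Longrightarrow\quad\|f_N-f\|_*\to0.
\end{equation}
Indeed, mollifying $f_N-f$ in $x$ at scale $\delta$ changes it by $\dv F$ with $\|F\|_1\les\delta$. For fixed $\delta$, the time primitive of the mollified function tends to $0$ uniformly, with all its spatial derivatives.

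\subsection{One frequency}

The next lemma produces a flux $\vartheta\alpha|a|$. It replaces the forcing $\pa_1a$ by a new forcing $\pa_1\tilde a$, at essentially no increase in the $L^1$ norm. All functions are real.

\begin{lemma}\label{lem:one}
There are $\vartheta,C_R>0$, depending only on $R$, with the following property. For every $a\in C_c^\infty(\Omega)$ and $\alpha,\eps>0$ there are $\tilde a,w\in C_c^\infty(\Omega)$ such that
\begin{gather}
\|\pa_1\tilde a\|_1\le\|\pa_1a\|_1+\eps,\qquad\|\tilde a\|_1\le\|a\|_1+\eps,\qquad\big\|\pa_1|\tilde a|-\pa_1|a|\big\|_*\le\eps,\label{one1}\\
\|w\|_{L^\infty H^{-1/2}}\le C_R\alpha,\qquad\|w\|_{L^\infty H^{-1}}+\|w\|_1\le\eps,\qquad\|w\|_2^2\le\vartheta\alpha\|a\|_1+\eps,\label{one2}\\
\big\|\NV_0(w)+\vartheta\alpha\,\pa_1|a|-\tfrac14\pa_1^2(\tilde a-a)\big\|_*\le\eps.\label{one3}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: layer decomposition.} Given $\eps'\ll\eps/(1+\vartheta\alpha)$, we approximate $a$ by
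\[
a^\flat=h\sum_{i=1}^{i_0}\sigma_i\,a_i(x_1)\,b_i(t,x_2),\qquad a_i=\beta*\mathbf 1_{[y_i,y_i+d_i]}.
\]
Here $h>0$, $\sigma_i=\pm1$, $\beta\ge0$ is a mollifier, $0\le b_i\le1$, and $a_ib_i\in C_c^\infty(\Omega)$. We require
\begin{equation}\label{layer}
\|\pa_1(a-a^\flat)\|_1\le\eps',\quad2h\sum_i\|b_i\|_1\le\|\pa_1a\|_1+\eps',\quad\Big\||a|-h\sum_i(a_ib_i)^j\Big\|_1\le\eps'\quad(j=1,2).
\end{equation}
To achieve this, first fix $\beta$ of small width $\delta$, so that $\pa_1(a-\beta*a)$ is small in $L^1$. Average $a$ over the cells of a much finer grid, which does not increase its variation in $x_1$. Round the values to multiples of a still smaller number $h$.

On each grid column $\R\times S$, decompose the resulting step function along the components of the sets where it is $\ge kh$ or $\le-kh$, $k\ge1$. This writes it as $h\sum\sigma_i\mathbf 1_{[y_i,y_i+d_i]}\mathbf 1_{S_i}$. Its modulus is the same sum without the signs, and its variation in $x_1$ is $2h\sum|S_i|$. Take smooth $b_i\le\mathbf 1_{S_i}$ close to $\mathbf 1_{S_i}$ in $L^1$. Since $\|a_i^j-\mathbf 1_{[y_i,y_i+d_i]}\|_1\les\delta$, we get \eqref{layer}.

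These objects are now fixed, and we let a parameter $N$ tend to infinity. Implicit constants may depend on everything except $N$.

\emph{Step 2: a train of packets.} Let $\ell=N^{-1/2}$, $c_N=\frac34N^2$ and $g(x)=e^{-|x|^2}$. Define
\[
Z=\Re e^{-tL}\big[e^{iNx_1}g(x/\ell)\big],\qquad Z'=N^{-1}\pa_1Z.
\]
Expanding $\omega_0$ at $N\e_1$ gives
\[
Z=\Re\Big[e^{i(Nx_1+N^3t/4)}\,g_N\Big(N^2t,\frac{x+c_Nt\e_1}{\ell}\Big)\Big],\qquad g_N(\tau')=e^{i\tau'\omega_N(D)}g,
\]
where $\omega_N(\xi)=\frac34(\xi_1^2-\xi_2^2)+\ell\,\omega_0(\xi)$. For $|\tau'|\le5R$ the profiles $g_N(\tau')$ are bounded in the Schwartz class.

Let $\Theta=c\,\langle\cdot\rangle^{-40}*\mathbf 1_{[0,1]^2}$ and $\Theta_N=\Theta((x+c_Nt\e_1)/\ell)$. Choose $c=c(R)$ so that $|Z'|\le\Theta_N$ for $|t|\le5RN^{-2}$. For these times $|\pa_1^j\pa_2^kZ|\les N^{j+k/2}\Theta_N$, and $\pa_1^2Z=-N^2Z+O(N^{3/2}\Theta_N)$. Also $|\nabla^j\Theta|\les\Theta$ and
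\begin{equation}\label{pu}
\sum_{l\in\mathbb Z}\int\Theta(y_1,y_2-l)\,dy_1=\|\Theta\|_1.
\end{equation}
Set $\vartheta=\|g\|_2^2/(16\|\Theta\|_1)$ and $\tau=2\alpha\ell\|\Theta\|_1/h$. We launch packets at the times
\[
t_{ikl}=\Big(k+\frac i{i_0+1}\Big)\tau+12RlN^{-2},\qquad k,l\in\mathbb Z,\quad|l|\le2R/\ell.
\]
For large $N$ the windows $|t-t_{ikl}|\le5RN^{-2}$ are pairwise disjoint. For fixed $i$ and $k$, we call the smallest interval containing the corresponding windows a \emph{sweep}. The union $\mathcal S$ of the sweeps in $[0,T]$ has measure $O(N^{-1})$, and $0\notin\mathcal S$.

Let $0\le\zeta\le1$ be smooth, equal to $1$ on $[-4R,4R]$ and supported in $[-5R,5R]$. For a function $W(t,x)$ put
\[
[W]_i=\sum_{k,l}\zeta\big(N^2(t-t_{ikl})\big)\,W(t-t_{ikl},x-l\ell\e_2).
\]
Let $\EE$ be $\sum_i[\Theta_N]_i$ with $\zeta$ replaced by $\mathbf 1_{[-5R,5R]}$. There are $O(N)$ windows in $[0,T]$, so
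\begin{equation}\label{env}
\EE\les1,\qquad\|\EE\|_{L^\infty L^2}\les\ell,\qquad\|\EE\|_1\les N^{-2}.
\end{equation}
Where $\zeta\ne1$, the center of the packet has $|x_1|\ge3R$. On $\Omega$ we then have $\Theta_N\les N^{-20}$, while $Z$ and its derivatives are $O(N^{-10}\Theta_N)$. So derivatives falling on $\zeta$ are harmless.

Each packet has squared $L^2_x$ norm $(\frac12+o(1))\ell^2\|g\|_2^2$, is concentrated at scale $\ell$, and moves in the $x_1$ direction at speed $c_N$. For each $i$ there is one packet per area $\ell\tau$ in the variables $(t,x_2)$. By Riemann sums, for $f\in C_c^\infty(\Omega)$,
\begin{equation}\label{avg}
c_Nf[Z]_i^2\wk\frac{4\vartheta h}\alpha f,\qquad c_Nf[Z']_i^2\wk\frac{4\vartheta h}{\alpha}f.
\end{equation}

\emph{Step 3: the perturbation.} Define
\[
\phi=\frac\alpha N\sum_i\sigma_ia_ib_i[Z]_i,\qquad w=M(\phi)=m+n.
\]
We have $\D Z=0$, and the leading term of $[L,f]Z$ is $\frac34\pa_1f\,\pa_1^2Z$. Therefore
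\begin{equation}\label{phi}
\begin{gathered}
\nabla\phi=\alpha\sum_i\sigma_ia_ib_i[Z']_i\,\e_1+O(\ell\EE),\qquad m=-\tfrac14\alpha N\sum_i\sigma_ia_ib_i[Z]_i+O(N^{1/2}\EE),\\
\nabla\D\phi=-\alpha c_N\sum_i\sigma_ia_i'b_i[Z']_i\,\e_1+O(N^{3/2}\EE),\qquad\D\phi=O(N\EE).
\end{gathered}
\end{equation}
At most one packet is present at any time. Hence
\[
\|m\|_{L^\infty H^{-1}}\le C_R\alpha\ell,\qquad\|m\|_{L^\infty L^2}\le C_R\alpha N\ell,\qquad\|n\|_{L^\infty L^2}\les\ell,\qquad\|w\|_1\les N^{-1}.
\]
By \eqref{avg}, $\|w\|_2^2\to\frac13\vartheta\alpha h\sum\|a_ib_i\|_2^2$. Interpolation and \eqref{layer} now give \eqref{one2} for large $N$.

By \eqref{quad},
\[
\NV_0(w)=\tfrac14\Delta\D\phi+\tfrac12\nabla\phi\cdot\nabla\D\phi+\N(2m+n,n).
\]
The last term and $\pa_2^2\D\phi$ are divergences of fields tending to $0$ in $L^1$. By \eqref{phi} and \eqref{avg}, the middle term converges to $-\vartheta\alpha h\,\pa_1\sum(a_ib_i)^2$ in the sense of \eqref{weakstar}. Thus
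\begin{equation}\label{NVw}
\Big\|\NV_0(w)+\vartheta\alpha h\,\pa_1\sum_i(a_ib_i)^2-\tfrac14\pa_1^2\D\phi\Big\|_*\to0.
\end{equation}

\emph{Step 4: concentrating the old forcing.} Let $X_i=2\alpha c_N[\Theta_N]_i$ and $Y_i=\int_0^t(X_i-h)\,dt'$. We work on $\Omega$. By \eqref{pu}, a complete sweep contributes $2\alpha\ell\|\Theta\|_1=h\tau$ to $\int X_i\,dt$, up to an error $O(N^{-10})$ in $C^3_x$. An incomplete sweep contributes a function whose $j$-th derivative in $x_2$ is $O(\ell^{1-j})$. Since $\pa_t\Theta_N=c_N\pa_1\Theta_N$, we also have $\pa_1Y_i=X_i/c_N+O(N^{-5})$ in $C^2_x$. So for $j\le2$,
\[
|Y_i|\les\ell,\qquad|\pa_2^jY_i|\les\ell+\ell^{1-j}\mathbf 1_{\mathcal S},\qquad|\nabla^j\pa_1Y_i|\les\ell^{-j}\EE+N^{-5}.
\]
For $f\in C_c^\infty(\Omega)$ write $f(X_i-h)=\pa_t(fY_i)-Y_i\pa_tf$. By \eqref{env} and $|\mathcal S|\les N^{-1}$, the function $\pa_1(fY_i)$ is $O(\ell)$ in $L^\infty L^2\cap L^1W^{2,1}$. Consequently
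\begin{equation}\label{conc}
fX_i\wk hf,\qquad\|\pa_1(fX_i-hf)\|_*\to0.
\end{equation}
The same holds after a spatial translation which keeps the support of $f$ in $\Omega$.

\emph{Step 5: the new forcing.} Put $f_i^-=\beta(x_1-y_i)b_i$ and $f_i^+=\beta(x_1-y_i-d_i)b_i$, so that $a_i'b_i=f_i^--f_i^+$. Define
\[
\nu_i^\pm=\tfrac12f_i^\pm\,\big(X_i(t,x)+X_i(t,x\mp d_i\e_1)\big),\qquad\tilde a_i=\int_0^{d_i}\nu_i^-(t,x-y\e_1)\,dy.
\]
Then $\nu_i^+$ is the translate of $\nu_i^-$ by $d_i\e_1$, so $\pa_1\tilde a_i=\nu_i^--\nu_i^+$. By \eqref{conc},
\begin{equation}\label{nu}
\nu_i^\pm\wk hf_i^\pm,\qquad\|\pa_1(\nu_i^\pm-hf_i^\pm)\|_*\to0.
\end{equation}
We set
\[
\tilde a=\sum_i\sigma_i\tilde a_i+\D\phi.
\]
By \eqref{nu}, $\|\pa_1^2\D\phi-\pa_1^2(\tilde a-a^\flat)\|_*\to0$. With \eqref{NVw} and \eqref{layer}, this proves \eqref{one3}.

The $\tilde a_i$ are nonnegative and have disjoint supports in time, and $\|\D\phi\|_1\to0$. Hence $|\tilde a|-\sum\tilde a_i\to0$ in $L^1$. The last two bounds in \eqref{one1} now follow from \eqref{nu}, \eqref{weakstar} and \eqref{layer}.

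For the first bound let $O_i=-\alpha c_N[Z']_i$. By \eqref{phi},
\[
\pa_1\tilde a=\sum_i\sigma_i\big[(\nu_i^-+f_i^-O_i)-(\nu_i^++f_i^+O_i)\big]+O(N^{3/2}\EE).
\]
Since $|O_i|\le X_i/2$, \emph{each function $\nu_i^\pm+f_i^\pm O_i$ is nonnegative}, and its $L^1$ norm is its integral. Integration by parts in $x_1$ gives $\int f_i^\pm O_i\to0$, while $\int\nu_i^\pm\to h\|b_i\|_1$. Therefore
\[
\limsup_{N\to\infty}\|\pa_1\tilde a\|_1\le2h\sum_i\|b_i\|_1\le\|\pa_1a\|_1+\eps'.\qedhere
\]
\end{proof}

\subsection{Many frequencies}

\begin{proposition}\label{prop:many}
Let $0\le A\in C_c^\infty((0,T)\times\R^2)$, and let $\e\in\R^2\simeq\mathbb C$ be a cube root of unity. There are $W_J\in C([0,T];L^2)$, supported in a fixed disc, with $W_J(0)=0$, such that as $J\to\infty$,
\begin{gather*}
W_J\to0\ \text{ in }L^\infty H^{-1/2}\cap L^1,\qquad\limsup\|W_J\|_2^2\le\|A\|_1,\\
\NV_0(W_J)=\dv(F_J-A\e),\qquad\|F_J\|_1\to0.
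\end{gather*}
\end{proposition}

\begin{proof}
Rotation by $2\pi/3$ preserves $\NV_0$, so we may assume $\e=\e_1$ and $A\in C_c^\infty(\Omega)$. Let $\alpha=J^{-3/4}$ and $a^0=A/(\vartheta J\alpha)$. For $j=0,\dots,J-1$, apply Lemma~\ref{lem:one} to $a^j$ with a parameter $\eps_j$, and call the outputs $a^{j+1}$ and $w^j$. We choose $\eps_j$ very small in terms of $J$ and of the smooth functions $w^0,\dots,w^{j-1}$.

By \eqref{one2}, $w^j$ is then as small as we wish in $L^\infty H^{-1}$ and in $L^{3/2}$. So for $i<j$ the quantities
\[
\sup_t|\langle w^i,w^j\rangle_{H^{-1/2}}|,\qquad|\langle w^i,w^j\rangle_{L^2_{t,x}}|,\qquad\|\N(w^i,w^j)\|_*\les\|w^i\|_3\|w^j\|_{3/2}
\]
can all be made smaller than $J^{-3}$. The sum $W=\sum w^j$ thus satisfies
\[
\|W\|_{L^\infty H^{-1/2}}^2\le C_R^2J\alpha^2+o(1)\to0,\qquad\|W\|_1\to0,\qquad\|W\|_2^2\le\|A\|_1+o(1).
\]
Sum \eqref{one3} over $j$. The forcing terms telescope, and by \eqref{one1} we may replace each $\pa_1|a^j|$ by $\pa_1a^0$. We obtain
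\[
\|\NV_0(W)+\pa_1A\|_*\le\tfrac14\|\pa_1(a^J-a^0)\|_1+o(1)\le\tfrac12\|\pa_1a^0\|_1+o(1).
\]
This tends to $0$, since $J\alpha\to\infty$.

Write $\NV_0(W)+\pa_1A=\pa_t\rho+\dv F$ with $\rho$ and $F$ tending to zero in the norms defining $\|\cdot\|_*$, and set $W_J=W-\rho$. The additional terms $-L\rho+\N(\rho-2W,\rho)$ form the divergence of a field with $L^1$ norm $\les\|\rho\|_{L^1W^{2,1}}+\|\rho\|_2(\|W\|_2+\|\rho\|_2)\to0$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Proof of (i)}

We use the following form of the construction in \cite[Section 4]{CCR}; see Propositions 4.1 and 4.4 and Lemma 4.3 there. After a rescaling which makes $|E|$ small,
\[
u=z+c\,\big|\nabla\Delta^{-1}\mathbf 1_{|D|>1/\delta}\,z\big|^2
\]
for a constant $c$ and a small $\delta>0$. Here $z\in X^{s,b}_{[0,T]}$ with $b>\frac12$, for the first symbol in \eqref{symbols}, and $z$ depends continuously on $u_0\in H^s$.

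By \eqref{ls}, $z$ satisfies \eqref{uloc}. By \eqref{str} with $p=4$, the quadratic term belongs to $L^2((0,T)\times\R^2)$. The same estimates show that the smooth approximations $u_j$ converge to $u$ in $L^2_{\rm loc}$. By \eqref{far}, $Bu_j\to Bu$ in $L^2_{\rm loc}$ as well. We may therefore pass to the limit in \eqref{NV}. \qed

\subsection{Proof of (ii)}

Let $q,q'$ correspond to two weak solutions in $H^{s_1}$, $s_1>-\frac12$, with the same datum. Weak continuity makes them bounded in $H^{s_1}$. Choose $-\frac12<s<\min(s_1,0)$, and use the same $A$ and $\lambda$ for both. By Proposition~\ref{prop:gauged}, $\Phi(q)$ and $\Phi(q')$ solve \eqref{GNV} with the same initial value. They coincide by Proposition~\ref{prop:uniq}, and $q=q'$ by \eqref{gauge}. \qed

\subsection{Proof of (iii)}

Let $-1<s\le-\frac12$. Call $(q,F)$ \emph{admissible} if $q\in C([0,T];H^s)$ satisfies \eqref{uloc}, $F\in L^1((0,T)\times\R^2)$, and $\NV(q)=\dv F$.

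We claim that for every admissible pair and every $\eps>0$ there is an admissible pair $(q+w,F')$ with $w\in C([0,T];L^2)$, $w(0)=0$, and
\begin{equation}\label{step}
\|w\|_{L^\infty H^{-1/2}}+\|F'\|_1\le\eps,\qquad\|w\|_2\le C\|F\|_1^{1/2}+\eps,
\end{equation}
where $C$ is an absolute constant.

The cube roots of unity span $\R^2$ with nonnegative coefficients. So, up to a small error in $L^1$, $F$ is a sum of three fields $A\e$ as in Proposition~\ref{prop:many}, with $\|A\|_1\les\|F\|_1$. We remove them one after another. Since
\[
\NV(q+W_J)=\dv(F-A\e+F_J)+2\N(q,W_J)+L_EW_J,
\]
it suffices to show that $W_JBq$, $qBW_J$ and $BW_J$ tend to $0$ in $L^1$.

On a large fixed disc, $q$ and $Bq$ are in $L^2_{t,x}$. The functions $W_J$ and $BW_J$ are bounded in $L^2$ and tend to $0$ in $L^{3/2}$. Approximating $q$ and $Bq$ by bounded functions settles this region. Next, $W_J(t)$ has mean zero, because it is compactly supported, $W_J(0)=0$, and $\NV_0(W_J)$ is the divergence of an $L^1$ field. Hence, outside the disc,
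\[
|BW_J(t,x)|\les|x|^{-3}\|W_J\|_{L^\infty H^{-1/2}}.
\]
By \eqref{uloc}, $(1+|q|)\langle x\rangle^{-3}$ is integrable. This proves the claim.

Now start from $q_0=-\frac14(u+\Delta\psi)$. By (i) and the identity $B\Delta\psi=4\pa^2\psi$, we have $\NV(q_0)=\dv F_0$ with $F_0\in L^1$. Apply \eqref{step} repeatedly, with parameter $2^{-j-2}\eps$ at the $j$-th step, $j\ge1$. The increments are summable in $C([0,T];H^{-1/2})$ and in $L^2((0,T)\times\R^2)$, and $\|F_j\|_1\to0$. So $q_j$ and $Bq_j$ converge in $L^2_{\rm loc}$, and the limit $q$ satisfies $\NV(q)=0$. The function $-4q$ is the required weak solution. Taking $\psi=k\psi_0$, $k\in\mathbb N$, with $\psi_0\ne0$ and $\eps$ small, gives infinitely many distinct solutions. \qed

\end{document}
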